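# Four-manifolds of bounded shadow-complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $n$, the closed 4-manifolds of shadow-complexity at most $n$ are generated by finitely many blocks glued along $S^1\times S^2$. This was known only for $n\le 1$. We deduce Martelli's finiteness conjecture for simply connected manifolds, up to homeomorphism and Seiberg–Witten invariants. We also give a linear lower bound for shadow-complexity. Finally, we show that finite generation fails for connected shadow-complexity, which answers a question of Koda, Martelli and Naoe.

## 1. Introduction

Manifolds are smooth, compact and oriented. A *shadow* of a closed connected 4-manifold $M$ is a locally flat simple polyhedron $X\subset M$ such that $M$ is obtained from a regular neighbourhood of $X$ by adding 3- and 4-handles [T]. The *shadow-complexity* $c(M)$ is the least number of vertices of a shadow [C]. The *connected complexity* $c^*(M)\le c(M)$ minimizes instead the largest number of vertices in one component of the singular set [KMN].

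A *block* is a 4-manifold, possibly disconnected, whose boundary components are copies of $S^1\times S^2$. Martelli's *elementary blocks* are
$$N_1=S^2\times D^2,\qquad N_3=S^2\times(\text{pair of pants}),\qquad M_1,\ M_{11},\ M_{111},\ M_2,\ M_{12},\ M_3 .$$
Here $M_{i\dots j}$ is the exterior in $S^1\times S^3$ of circles representing $x^i,\dots,x^j$, where $x$ generates $\pi_1$.

**Previous results.**

- Martelli [M1] proved that *special* shadows with at most $n$ vertices give only finitely many closed manifolds.
- Martelli [M2] proved that $c(M)=0$ exactly when $M$ is glued from elementary blocks, up to connected sums with $\pm\mathbb{CP}^2$.
- Koda, Martelli and Naoe [KMN] proved that twelve more blocks generate the manifolds with $c^*\le1$. Using fundamental groups, they also showed that $c^*$ is unbounded, without an explicit lower bound (see [N2, §1]).
- Naoe [N1] classified the 2-knots of shadow-complexity zero, and those of complexity one whose group is not $\mathbb Z$.

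These classifications rest on case analyses specific to low complexity. Two general problems were left open. Koda, Martelli and Naoe asked whether finitely many blocks generate all manifolds with $c^*\le n$, for each $n$ [KMN, §2.5]. Martelli conjectured that each complexity contains only finitely many irreducible simply connected manifolds [M2, Conjecture 1.13].

**New results.**

**Theorem A.** *For every $n$ there is a finite set $\mathcal Q_n$ of blocks with the following property. Every closed 4-manifold with $c\le n$ is diffeomorphic to $M'\#a\mathbb{CP}^2\#b\overline{\mathbb{CP}}{}^2$, where $M'$ is glued from one member of $\mathcal Q_n$ and some elementary blocks.*

**Theorem B.** *For every $n$ there are a finite set $\mathcal F_n$ of closed 4-manifolds and a number $r_n$ with the following property. Every simply connected $M$ with $c(M)\le n$ is a connected sum of copies of $\pm\mathbb{CP}^2$ and $S^2\times S^2$ with a manifold obtained from a member of $\mathcal F_n$ by surgery on at most $r_n$ circles. Among these manifolds $M$:*

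1. *the irreducible ones fall into finitely many homeomorphism types;*
2. *those with $b^+>1$ and $SW\ne0$ are blow-ups of manifolds for which the pair (intersection form, Seiberg–Witten function) takes finitely many values.*

For example, knot surgery on a K3 surface along a knot $K$ gives a homeomorphic manifold whose Seiberg–Witten function is the Alexander polynomial of $K$ [FS2]. Only finitely many Alexander polynomials therefore occur in each complexity. In particular, $c$ is unbounded on a single homeomorphism type.

**Theorem C.** *If $M$ is simply connected, $b^+(M)>1$ and $SW_M\neq0$, then $c^*(M)\ge b^+(M)-2$.*

**Theorem D.** *For all sufficiently large $n$, no finite set of blocks generates all closed 4-manifolds with $c^*\le n$.*

We do not prove Martelli's conjecture up to diffeomorphism. What remains is the choice of the circles in Theorem B. The sets $\mathcal Q_n$ come from a compactness argument and are not computed.

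The proof of Theorem A first cuts $M$ along lens spaces (§2). Handle slides then rearrange the shadow into boundedly many pieces joined by chains of 2-handles (§§3–4). Finally, minimal chains are shown to be bounded (§§5–6). Cutting along $S^3$ and $S^1\times S^2$ comes from [M2, KMN]. The limit slopes and sphere twists of §§5–6 extend ideas of [M1]. The bookkeeping with powers of two in §7 follows [M2] and [N1, §5].

## 2. Networks and lens spaces

Call a closed 3-manifold *trivial* if each component is $\#_h(S^1\times S^2)$ for some $h\geq 0$. If $\partial N$ is trivial, filling it with 1-handlebodies gives a well-defined closed manifold $\widehat N$ [LP]. Attaching a 3-handle to $N$ changes neither the triviality of $\partial N$ nor $\widehat N$.

We write $\Delta$ for the intersection number of slopes on a torus and call it their distance. Slopes at distance 1 are *adjacent*.

A *piece* is a 4-manifold $A$ with disjoint solid tori, its *ports*, in $\partial A$. Let $E(A)$ be the exterior of the ports in $\partial A$. A *network* is a finite union of pieces with some ports glued in pairs by orientation-reversing diffeomorphisms. Each glued pair is an *edge*. An edge has a core circle, a boundary torus, and a meridian $\mu$ on that torus. A network $\mathcal N$ is *closed* if all ports are glued and $\partial\mathcal N=\bigcup E(A)$ is trivial.

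Put $U=S^1\times D^2$. We use the following pieces.

- $O$ is $U\times I$ with the single port $U\times0$. Gluing $O$ to a port simply forgets that port.
- $D$ is a 2-handle, with its attaching region as port.
- $P$ is (pair of pants)$\times D^2$, with three ports.
- $J_d$, for $d=0,1,2$, is $U\times I$ with two *end ports* $U\times\partial I$ and a *middle port*. The middle port is a neighbourhood of a curve $f\subset\partial U\times\frac12$ at distance $d$ from the meridian of $U$. Thus $E(J_d)$ is (pair of pants)$\times S^1$, with fibre $f$. The three ports of $J_1$ are symmetric.
- $C$ is $J_2$ with one end port forgotten. So $E(C)$ fibres over an annulus with one cone point of order 2.
- $C_3$ is the mapping torus of the order 3 rotation of $B^3$, with one port along a regular fibre of the boundary.

Cut a shadow along circles in its regions into neighbourhoods of the components of its singular set, discs, pairs of pants and Möbius bands (see [M2, §2]). The last three thicken to $D$, $P$ and $C\cup O$. The singular circles give $J_1$, $C$ and $C_3$. The other components give *vertex pieces*, and the gleams determine the gluings.

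So a shadow of $M$ with at most $n$ vertices gives a closed network with $\widehat{\mathcal N}=M$. Its vertex pieces range over a finite set and have at most $6n$ ports in total.

### Reductions

A *sum* along two disjoint circles in a 4-manifold removes their neighbourhoods and identifies the resulting boundaries. Homotopic links in a 4-manifold are isotopic, so circles are specified by their homotopy classes. The *basic manifolds* are:

- $S^4$ and $\pm\mathbb{CP}^2$;
- $S^1\times S^3$ with the circles $x,x^2$, or with the circle $x^3$;
- $\#_2(S^1\times S^3)$ with the circles $x,y,xy$.

A circle is *marked* if it is null-homotopic, homotopic to one of these circles, or homotopic in $\widehat{\mathcal N}$ to the core of an edge. Summing with $\#_2(S^1\times S^3)$ along $x$ and $y$ performs an ordinary connected sum.

We say that $\mathcal N$ *reduces to* $\mathcal N'$ if $\widehat{\mathcal N}$ is obtained from $\widehat{\mathcal N'}$ and basic manifolds by sums along marked circles, and every core of $\mathcal N$ is homotopic to a marked circle of a summand. This relation is transitive. In each move below, every old core is null-homotopic or parallel to a new marked circle, and we will not repeat this.

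**Lemma 2.1.** *Theorem A holds if the networks of shadows with at most $n$ vertices reduce to finitely many networks.*

*Proof.* For each of these finitely many $\mathcal N'$, put in $\mathcal Q_n$ the exterior in $\widehat{\mathcal N'}$ of all cores and of one trivial circle per component. Parallel copies of a circle are produced by $M_{111}$, and unused circles are refilled by $M_1$. The exteriors of the listed circles in basic manifolds are $M_{12}$, $M_3$ and $N_3$. Removing a trivial circle adds a connected summand $N_1$, and connected sums are realized by $N_3\cup M_1$. Finally, write each $\pm\mathbb{CP}^2$ as $S^4\#\pm\mathbb{CP}^2$ with its circles in $S^4$. ∎

### Cutting along lens spaces

Let $L(\mu,\lambda)$ be the union of two solid tori with meridians $\mu$ and $\lambda$.

**Proposition 2.2.** *The edges of a closed network can be ordered, directed and given slopes $\lambda_e$ so that the following hold.*

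1. *If $e$ leaves $A$, then $\lambda_e$ bounds a disc in $E(A)$ filled along the slopes of the earlier edges.*
2. *Filling $E(A)$ along the slopes of all its edges gives a trivial manifold.*
3. *Disjoint copies of $L_e=L(\mu_e,\lambda_e)$ cut $\widehat{\mathcal N}$ into manifolds $W_A$. Each $W_A$ is obtained from $A$ by gluing $L_e\times I$ to each incoming port and adding 3- and 4-handles.*

*Proof.* A free group contains no $\mathbb Z^2$. So if there is an edge, some boundary torus of some $E(A)$ compresses in $E(A)$. Direct its edge $e$ away from $A$, and let $\lambda_e$ be the compressing slope.

Compression gives a sphere in $\partial A$ that cuts off a punctured $L_e$ containing the port. Attach a 3-handle to $A$ along this sphere, so that $L_e$ becomes a boundary component of $A$. Cut off its collar $L_e\times I$ and regard the collar as part of the terminal piece of $e$.

On the terminal piece, this fills $E$ along $\lambda_e$. On $A$, it fills $E$ along $\lambda_e$ and removes an $S^1\times S^2$ summand. Ignoring the two new boundary copies of $L_e$, we have a network with trivial boundary and one edge fewer. Repeat. ∎

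If $\Delta(\mu_e,\lambda_e)$ is 0 or 1, then $L_e$ is $S^1\times S^2$ or $S^3$, and we can *cut* $e$. This means gluing to each of its two ports a copy of $O$, respectively $D$, whose solid torus $E$ has meridian $\lambda_e$.

Cutting is a reduction. On the terminal side it fills the collar with $S^1\times B^3$ or $B^4$. On the initial side it adds nothing, or adds a 2-handle that is cancelled by a 3-handle.

## 3. Words and moves

A *word* is a network with two free ports and $E\cong T^2\times I$. Words can be concatenated and reversed. The meridians at the ends and junctions of a concatenation are slopes on a single torus, and we call them its *slopes*.

A *cap* is a network with one free port, for which $E$ is a solid torus. We write $\lambda$ for the meridian of this solid torus. If $w$ is a word, then $Ow$ is a cap whose $\lambda$ is the first slope of $w$. Words and caps may have an extra closed boundary component, which is ignored and kept fixed.

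Glue a cap $B$ to the middle port of $J_d$ so that $\Delta(\lambda,f)=1$. The result $J_d\cup B$ is a word, called a *twist along $f$*. Its last slope is obtained from its first by a power $\tau_f^{\,e}$ of the Dehn twist, where $|e|=\Delta(\mu,\lambda)$ is computed at the port of $B$. We orient the torus as the boundary of what precedes the word. Then $e$ is unchanged by reversal, and its sign is the *sign* of the twist.

A *step* is a twist $J_d\cup D$. It is *short* if $d=1$ and *long* if $d=2$. Thus a step is a 2-handle attached along its *curve* $f$, with framing $\pm1$ relative to the torus. A *chain* is a concatenation of steps, possibly empty. Note that $D$ is $O$ followed by a short step.

We use the Farey tessellation, whose edges join adjacent slopes. A step *crosses* a Farey edge if its two slopes lie strictly on opposite sides. The slopes of a short step are adjacent, so it crosses nothing. In suitable coordinates, a long step runs from $-2$ to $2$, has curve $0$, and crosses exactly the edges $\{\infty,k\}$ with $k=-1,0,1$. We call $\infty$ its *centre*. This gives the first of two facts.

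**(F1)** If a step crosses a Farey edge with endpoint $g$, then $g$ is within distance 1 of its curve. Moreover, $g$ is either its curve or adjacent to one of its slopes.

**(F2)** Suppose $x,y\in\mathbb Q\setminus\mathbb Z$ are both within distance 2 of a slope $h\ne\infty$. Then they lie in the same or consecutive intervals $(k,k+1)$. If both are adjacent to $h$ and the intervals differ, then $h$ is the integer between them.

To prove (F2), note that $|x-h|$ is $\Delta(x,h)$ divided by the two denominators. It is at most $\frac12$ if $h\notin\mathbb Z$, and less than 1 if $h\in\mathbb Z$. The last assertion holds because Farey edges do not cross.

We now describe three moves.

**Merging.** Let $g$ be adjacent to the first slope of a word $w$, and at distance $d\in\{1,2\}$ from the last. Glue $Ow$ to an end port of $J_d$, with fibre $g$. *The result is diffeomorphic to $w$, with the middle port of $J_d$ as first port.*

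Indeed, $J_d$ is a collar on the last port of $w$. Its middle port is a neighbourhood of $g$, pushed into the solid torus $E(Ow)$. Since $\Delta(g,\lambda)=1$, this curve is isotopic to the core, which is the core of the forgotten first port.

Call $w$ *integral with centre $g$* if both its end slopes are adjacent to $g$. By merging and the symmetry of $J_1$, such a word is the twist $J_1\cup Ow$ along $g$. In particular:

- a short step is a twist with cap $D$ along either of its two centres;
- a long step is a twist with $|e|=1$ along its curve, and a twist with $|e|=4$ along its centre.

**Sliding.** Suppose an annulus in the boundary of a network joins the fibre of a twist $J_d\cup B$ to a curve $g$ on the torus of an edge, with $d'=\Delta(g,\mu)\le2$. *Then we may delete the twist and insert $J_{d'}\cup B$ along $g$ at that edge, with the same $e$.*

Indeed, $B$ is attached along a framed knot to the network with the twist deleted, and the annulus gives an isotopy of this knot. Here and below, annuli are embedded and meet the twists and tori that they join only at their ends.

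**Splitting.** *A twist $J_0\cup B$ is the connected sum of $U\times I$ and $\widehat{B\cup D}$.*

To see this, write $U\times I$ as (annulus)$\times D^2$. The middle port lies in $\delta\times D^2$ for a small disc $\delta$. The union $(\delta\times D^2)\cup B$ has boundary $L(f,\lambda)=S^3$, and replacing it by a ball gives back a disc bundle over the annulus.

The same summand splits off if the fibre of a twist bounds a disc in the boundary of the network, because $B$ is then attached along an unknot. If the twist is a step, the summand is $\pm\mathbb{CP}^2$. Indeed, $B\cup D$ is then a ball with one 2-handle and boundary $S^3$, so [GL] applies.

## 4. Bounding the number of nodes

We now regard a network as a collection of pieces, called *nodes*, whose ports are joined by chains.

**Proposition 4.1.** *The network of a shadow with at most $n$ vertices reduces to a disjoint union of networks $OsO$, with $s$ a chain, and one further network. The collection of nodes of the latter ranges over a finite set depending only on $n$.*

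The proof occupies this section. We begin with a lemma.

**Lemma 4.2.** *Let $w=rZsyt$, where $r,s,t$ are chains, $y$ is a word (possibly empty), and $Z=J_2\cup B$ is a twist along $f$. After moving some steps from $r,s,t$ onto the end of $B$, one of the following holds.*

*(a) $Z$ can be removed. That is, it can be traded either for a twist $J_1\cup B$ inserted in $r$, $s$ or $t$, or for at most one step and a separate closed network $B\cup D$ or $B\cup O$.*

*(b) In suitable coordinates, $f=\infty$ and $Z$ runs from $-\frac12$ to $e-\frac12$ with $e\ge2$. The slopes of each of $r,s,t$ lie in a single interval $(k,k+1)$.*

*Suppose in case (b) that some slope is adjacent to the first slope of $w$ and within distance 2 of the last. Then $y$ is nonempty. If moreover $y$ is integral, then $e=2$, the centre of $y$ is $1$, and $t$ lies in $(0,1)$.*

*Proof.* Slide every step of $r,s,t$ with curve $f$ to the edge between $J_2$ and $B$.

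If some slope of $r,s,t$ is now within distance 1 of $f$, slide $Z$ there, and split if the distance is 0. If $|e|\le1$, then $\partial B$ is $S^1\times S^2$ or $S^3$. In that case $B$ is a sum of $\widehat{B\cup O}$ with $O$ or $D$, and $Z$ becomes empty or a long step. These cases give (a).

Otherwise no slope of $r,s,t$ is an integer or $\infty$. By (F1), none of their steps crosses an edge $\{\infty,k\}$. This is (b).

For the last statement, (F2) shows that $t$ lies below $1$, while $s$ lies in $(e-1,e)$. So $y$ is nonempty. If $y$ is integral, apply (F2) to its ends. ∎

**Step 1: removing $P$, $C_3$ and fibre slopes.** Apply Proposition 2.2. In a trivial filling of (pair of pants)$\times S^1$, either some slope is adjacent to the fibre or all slopes equal the fibre.

- For a piece $P$, the fibre is $\mu$. In the first case, cut the corresponding edge and delete $P\cup D=U\times I$. In the second, cut all three edges, which splits off a basic manifold.
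- A filling of $E(C_3)$ with $\lambda\ne\mu$ has first homology of order $9\Delta(\lambda,\mu)$. So $\lambda=\mu$, and cutting splits off a basic manifold.
- If $\lambda=f$ at a port of $J_1$, cut that edge. Then $J_1\cup D$ is a ball whose ports form an unlink. Adding a 3-handle turns it into $D\#D$, so we replace it by two copies of $D$.

Each operation lowers the number of pieces $P,C_3,J_1$. We reapply Proposition 2.2 and continue until no operation applies. The equality $\lambda=f$ never holds at $C$, since it would produce an $\mathbb{RP}^3$ summand.

**Step 2: decomposition into caps.** The fillings of $E(J_1)$ and $E(C)$ are now Seifert fibred. A Seifert manifold with compressible boundary is a solid torus and has at most one singular fibre. A trivial closed one has at most two. By Proposition 2.2:

- each piece other than a vertex piece has at most one outgoing edge, which comes after its other edges;
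- each $J_1$ or $C$ has an incoming edge with $\Delta(\lambda,f)=1$.

Keep as nodes the vertex pieces, and all pieces with two incoming edges that lie on directed paths from vertex pieces. There are at most $6n$ pieces of the second kind. Call the collar $L_e\times I$ at an outgoing edge of a kept piece a *source*.

What remains is a union of trees, each containing at most one source. Each tree is a cap glued to a kept piece, or two caps glued to each other. The second case arises at a piece with no outgoing edge: break one of its edges, leaving an edge with $\Delta(\lambda,f)=1$ intact if the piece is $J_1$ or $C$.

These caps are built from $O$, $D$ and sources by three operations. Each takes a cap $B$ with $\Delta(\lambda,f)=1$ and does one of the following:

- (α) glues $B$ and another cap to $J_1$;
- (β) glues $B$ to the end port of $C$;
- (γ) glues $B$ to the middle port of $C$.

In all three cases $B$ is *narrow*: some slope is adjacent to $\lambda$ and within distance 2 of $\mu$. If $B=Ow$, merging shows that (α) appends the integral word $w$ to the other cap, and that (β) reverses $w$. Operation (γ) gives $O(J_2\cup B)$.

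We now rewrite the caps up to sums, preserving their boundaries and ports. The 3-handles of Proposition 2.2 can be attached to the new network as before, so these rewritings are reductions.

**Step 3: caps without a source.** From now on, $Z$ and $Z'$ denote twists $J_2\cup Oq$ with $q$ a chain. By merging, removing such a twist leaves only chains and possibly a separate network $OqO$. Two such twists along the same slope in a word can be combined into one, by sliding one to the middle edge of the other and merging.

Every cap without a source can be rewritten as $Os$ or $OZs$, with $s$ a chain. This follows by induction on (α)–(γ), because Lemma 4.2 removes $Z$ from a narrow cap $OZs$.

Suppose two such caps are glued together. We obtain $OwO$, where the end slopes of $w$ are within distance 1. If $w=ZsZ'$, apply Lemma 4.2 with $y=Z'$. In case (b), both end slopes lie in $(-1,0)$, so $Z'$ runs from $(e-1,e)$ to $(-1,0)$. By (F2) its fibre is $\infty$, and we combine $Z$ with $Z'$.

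So in all cases at most one twist $Z$ remains, and Lemma 4.2 removes it. The result is a union of networks $OsO$.

**Step 4: caps with a source.** Consider the following forms, in which $r,s,t,s',t'$ are chains.

1. A source followed by a chain.
2. $Orw_0t$, where the word $w_0$ is a cap of form 1 glued to $J_1$ or $J_2$.
3. $Ow$, where $w$ or its reverse is $rZsyt$, with $y$ integral and $Oy$ of form 2.
4. $OZ's'wt'$, with $w$ integral and $Ow$ of form 3.
5. $O(J_2\cup B)s$, with $B$ of form 1, 2 or 3.

Each form has boundedly many nodes. If the narrow input of (α) has no source, then (α) only appends a chain, which preserves every form. If the narrow input of (α), (β) or (γ) has form 1, 2 or 3, then the output has one of the five forms.

*Claim.* A narrow cap of form 4 or 5 can be rewritten in form 1, 2 or 3, or else its source can be split off in a closed network with boundedly many nodes.

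For form 5 this is Lemma 4.2 with $y$ empty, followed by merging.

For form 4, read $w$ in the direction in which it is $rZsyt$. We use induction on the number of steps in $r,s,t$. Apply Lemma 4.2 to $w$, and then to $Z's'wt'$. The second application does not alter $w$. Let $f'$ be the fibre of $Z'$.

We reach form 3 if either twist is removed, or if the two twists have the same fibre. We also reach form 3, by sliding $Z'$, if a slope of $r,s,t$ is within distance 1 of $f'$. Suppose none of this happens.

The second application shows that the centre $g$ of $w$ is adjacent to $f'$, and that $\{g,f'\}$ separates the end slopes of $w$. Use the coordinates of the first application. Then:

- $r$ lies in $(-1,0)$ and ends at $-\frac12$;
- $s$ starts at $\frac32$;
- $t$ lies in $(0,1)$ and starts at a slope adjacent to $1$, hence at a slope $\ge\frac12$.

By (F2) we have $g=0$, so $f'=1/j$ for an integer $j$. Since the fibres differ, $j\ne0$. Since $-1$ is adjacent to $-\frac12$ and $1$ is adjacent to $\frac32$, also $j\ne\pm1$.

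The edge $\{0,1/j\}$ separates the ends of $w$, so it is crossed by $r$ if $j\le-2$ and by $t$ if $j\ge2$. By (F1), the crossing step is long with curve $f'$, and hence has centre $g$. Slide this step along $g$ to an end of $w$, and count it as part of $s'$ or $t'$. The rest of $w$ is still integral with centre $g$ and has fewer steps. This proves the claim.

By induction, every cap with a source can be rewritten with boundedly many nodes. Only boundedly many trees contain a source or end at a kept piece, and Step 3 handles all the others. The new nodes are copies of $O$, $J_1$ and $J_2$. This proves Proposition 4.1. ∎

## 5. Divergent gluings of 3-manifolds

For an oriented torus $T$, let $\mathcal T_T$ be the trivalent tree dual to the Farey tessellation, with a base vertex $o_T$. The triangles at a slope $g$ form a line $\ell_g$. We call its ends $g^+$ and $g^-$, where $\tau_g$ translates towards $g^+$. The remaining ends of $\mathcal T_T$ are the irrational slopes. Boundary tori carry the boundary orientation.

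**Lemma 5.1.** *Let $E$ be a 3-manifold whose boundary is a nonempty union of tori, grouped in pairs $T,\bar T$. Consider a sequence of gluings of these pairs, each giving a trivial manifold. Suppose that for every $T$ the image of $o_{\bar T}$ converges to an end $\xi_T$ of $\mathcal T_T$. Then one of the following holds.*

*(a) For some $T$, we have $\xi_T=g^\pm$, and $g$ bounds a disc in $E$.*

*(b) For some $T\ne T'$, we have $\xi_T=g^+$ and $\xi_{T'}=g'^-$, and an annulus in $E$ joins $g$ to $g'$.*

*(c) Some prime factor of $E$ is $T^2\times I$, and its two limits are the same irrational slope.*

*Proof.* We first record a fact about trees.

(†) If lines in $\mathcal T_T$ avoid a fixed neighbourhood of $\xi_T$, then their images under the gluings converge to $\xi_{\bar T}$.

Indeed, seen from the image of $o_{\bar T}$, the lines eventually lie behind a fixed vertex of $\mathcal T_T$. The images of that vertex converge to $\xi_{\bar T}$.

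Suppose that (a)–(c) all fail. Replace $E$ by its prime factors with boundary. The glued manifolds remain trivial. Then cut along the JSJ tori.

For the induction, we also allow a boundary torus to be Dehn filled along slopes $\lambda_i$ whose lines converge to an end, which we again call its limit. So we have finitely many hyperbolic or Seifert parts. Each boundary torus is a JSJ torus, is divergently glued, or is divergently filled. The following conditions hold.

- The limit of a solid torus is not an end of its meridian line.
- The two limits of a part $T^2\times I$ differ. (Equal rational limits would give (b), since the two boundary orientations are opposite.)
- No other Seifert part, with fibre $f$, has both $f^+$ and $f^-$ among its limits.

Take such a nonempty system with trivial glued manifolds and the fewest parts. Perform the fillings. No remaining torus is $\pi_1$-injective. So along a subsequence, some part $\Sigma$ becomes closed and trivial, or has compressible boundary. By Thurston's Dehn filling theorem, $\Sigma$ is not hyperbolic.

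Suppose $\Sigma$ is a solid torus or $T^2\times I$. If it becomes closed, it is a union of two solid tori whose meridian lines move apart. Their intersection number then tends to infinity, which contradicts triviality. So $\Sigma$ becomes a solid torus whose meridian line avoids a neighbourhood of the limit on its boundary. By (†), we may regard it as a divergent filling of the neighbouring part, with the same limit as before. This contradicts minimality.

So $\Sigma$ is some other Seifert manifold. The filling slopes eventually differ from the fibre $f$. The base must become a disc with at most one cone point, or a sphere with at most two. Hence some filling slope is adjacent to $f$, and its limit is, say, $f^+$.

Use coordinates from a section, with $f=\infty$ and $f^+=+\infty$. No limit is $f^-$, so all the filling slopes are bounded below. Their sum $\sigma_i$ therefore tends to $+\infty$.

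If $\Sigma$ becomes closed, its Euler number diverges. Its first homology is then finite and nonzero, a contradiction. So $\Sigma$ becomes a solid torus, with meridian $-\sigma_i+\text{const}$. The meridian lines converge to $f^-$.

If the remaining boundary torus is divergently glued, (†) applies as before. If it is a JSJ torus, we obtain a divergent filling of the neighbouring part with limit an end of $\ell_f$. Fibres do not match across JSJ tori, so the three conditions persist. Both cases contradict minimality. ∎

## 6. Minimal networks and the proof of Theorem A

Fix the nodes and the pairing of their ports. For the torus $T$ of each port, choose $o_T$ on the meridian line. Each chain defines a gluing $\phi:\bar T\to T$.

The *weight* of a network is the number of short steps plus twice the number of long steps. Its *size* is the sum over the chains of the tree distances from $o_T$ to $\phi(o_{\bar T})$. A closed network is *minimal* if it does not reduce to one with the same nodes and lexicographically smaller (weight, size). Every closed network reduces to a minimal one.

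**Proposition 6.1.** *There are only finitely many minimal networks with given nodes.*

We need one more move.

**Shifting.** Suppose an annulus joins the meridians of two distinct edges, or a disc bounds the meridian of one edge. Cut the network open at these edges. Together with meridian discs, the annulus or disc forms a sphere in the boundary.

The square of the twist about this sphere is isotopic to the identity, since $\pi_1SO(3)=\mathbb Z/2$. It therefore extends over the 4-manifold. Hence we may change the two gluings by $\tau_\mu^{2}$ and $\tau_{\mu'}^{-2}$, or the single gluing by $\tau_\mu^{\pm2}$, without changing the manifold.

**Lemma 6.2.** *The weight can be lowered in each of the following situations.*

- *(R0) Two consecutive steps have slopes $x,u,x$.*
- *(R1) A step is a twist along $g$, and $g$ bounds a disc or is joined by an annulus to the meridian of an edge.*
- *(R2) An annulus joins the curve of a long step to a slope within distance 1 of the meridian of an edge.*
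- *(R3) Two steps are twists of opposite signs along curves joined by an annulus.*
- *(R4) An annulus joins the meridian of an edge between two short steps to the meridian of another edge.*

*Proof.* (R0) The two steps can be written as 2-handles on parallel curves, with framings $+1$ and $-1$. A handle slide turns one into a 0-framed meridian of the other. So the pair amounts to surgery on an interior circle homotopic to the core or to its square. This is a sum with basic manifolds, and we delete both steps.

(R1) Slide and split.

(R2) Slide the step so that it becomes short, or use (R1).

(R3) Slide one step next to the other, moving a step with $|e|=1$ if there is one. If the two values of $|e|$ agree, (R0) applies. Otherwise, in suitable coordinates, the slopes are $-2,2,1$. The slope $1$ is adjacent to the curve $0$ of the long step, so (R2) applies.

(R4) Shift until the outer slopes of the two short steps are equal or adjacent. Then use (R0) or (R1). ∎

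In a minimal network we define certain Farey edges, called *gates*.

- The gate of a long step joins its curve to its centre.
- Consider an edge between two short steps with slopes $x,u,y$. By (R0) and (R1), we can choose coordinates with $u=\infty$, $x=0$ and $y\ge2$. The gate of this edge is $\{\infty,1\}$. Note that $1$ is a centre of the first step.

**Lemma 6.3.** *In a minimal network, consider segments of chains lying as parallel layers in a possibly punctured $T^2\times I$, all read in the same direction. No gate has an endpoint at the meridian of an edge other than its own, and no step crosses a gate backwards.*

*Proof.* For the gate of a long step, (R2) shows that no meridian is within distance 1 of its curve. By (F1), a step crossing the gate has the same curve. Crossing backwards is then excluded by (R3).

For a gate $\{\infty,1\}$ as above, the meridian $1$ is excluded by (R1), and a second meridian $\infty$ by (R4). Any crossing is excluded by (F1) and (R2). ∎

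Thus, within one chain, each gate strictly separates the earlier slopes from the later ones, and the gates are distinct. Only finitely many Farey edges separate two given slopes. Each interior slope of a chain is an endpoint of a gate or a slope of a long step. Therefore:

(∗) *There are only finitely many segments of minimal chains with given end slopes.*

*Proof of Proposition 6.1.* Suppose we have infinitely many distinct minimal networks. Pass to a subsequence in which each gluing $\phi$ is constant or divergent with limits. By (∗), we may assume that the chains with constant gluing are constant. So some gluing diverges.

Let $E$ be the union of the exteriors of the nodes and of the constant chains, and apply Lemma 5.1. We freely pass to further subsequences.

*Rational limits.* Suppose $\xi_T=g^+$. We claim that the chain starting at $T$ has a constant initial segment ending either at the slope $g$, or with a step that is a positive twist along $g$.

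If the chain visits $g$, this follows from (∗). Otherwise, take coordinates with $g=\infty$, $g^+=+\infty$ and negative first slope. The last slope eventually exceeds 4. Every gate separates these two slopes. So a gate with an endpoint in $[1,3]\cup\{\infty\}$ has the form $\{\infty,k\}$.

The chain visits $2$ or crosses $\{\infty,2\}$. If it visits $2$ between two short steps, the gate there is $\{2,\infty\}$, and the preceding step runs from 1 to 2. Otherwise some long step has the slope $2$ or crosses $\{\infty,2\}$. Its centre lies in $[1,3]\cup\{\infty\}$, so its gate contains $\infty$.

In each case we have found a positive twist along $\infty$ with slopes in $\frac12\mathbb Z\cap[-2,6]$. By (∗), this proves the claim. The same holds for $g^-$ with a negative twist.

*Case (a).* The disc extends through the initial segment. If the segment ends with a twist, (R1) lowers the weight. If it ends at the slope $g$, shifting lowers the size.

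*Case (b).* The two initial segments share no edge. Otherwise they would lie in one chain, whose gluings would all take one fixed slope to another. These gluings would differ by powers of a single Dehn twist, and then $\xi_T$ and $\xi_{T'}$ would have the same sign.

So the annulus extends through both segments to an embedded annulus. If both segments end with twists, (R3) applies. If exactly one does, (R1) applies. If they end at the slopes $g$ and $g'$, shifting by $\tau_g^{-2}$ and $\tau_{g'}^{2}$ lowers the size.

*Case (c).* Let $\xi$ be the common irrational limit at the tori $T,T'$. Fix a Farey edge separating the first slope at $T$ from $\xi$. The chains starting at $T$ eventually touch or cross it. By (∗), the segment up to the first such moment has finitely many possibilities.

By a diagonal argument, the initial segments stabilize to an infinite chain. It has infinitely many gates, each separating its first slope from $\xi$. The same holds at $T'$.

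All but finitely many gates of the first infinite chain also separate the first slope at $T'$ from $\xi$. The second chain touches such a gate or crosses it towards $\xi$. The two chains leave the product in opposite directions, so a crossing is backwards. The finite segments involved are eventually disjoint, because the lengths of the chains tend to infinity. This contradicts Lemma 6.3. ∎

*Proof of Theorem A.* In a minimal closed network $OsO$, the end slopes are equal or adjacent. So there is no gate, and $s$ is empty or a single short step. The closed manifold is then $S^1\times S^3$ with core $x$, or $S^4$. Both are basic. The theorem now follows from Propositions 4.1 and 6.1 and Lemma 2.1. ∎

## 7. Simply connected manifolds

We use three facts about closed manifolds with $b^+>1$.

- **(SW1)** The invariants vanish if the manifold splits along $S^3$, or along a lens space with finite fundamental group, into two parts with $b^+>0$ [KM].
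- **(SW2)** They vanish if there is an embedded sphere of square zero that is nonzero in rational homology [FS1].
- **(SW3)** Suppose $M$ is obtained from $F$ by surgery on circles forming a basis of $H_1(F;\mathbb Z)$. Then the intersection forms and spin$^c$ structures correspond, and $SW_M=\pm SW_F$, where $SW_F$ is evaluated on the top class of the Picard torus. This follows from the surgery formula in [KLS, §1].

*Proof of Theorem B.* Let $M'$ be glued from $Q\in\mathcal Q_n$ and elementary blocks, as in Theorem A. If $Q$ is empty, use one of the elementary blocks in its place. Call the copies of $S^1\times S^2$ along which we glue *necks*. Since $M'$ is simply connected, the dual graph is a tree. The blocks $M_2$ and $M_3$ do not occur, since they would give $\pi_1M'$ a quotient $\mathbb Z/2$ or $\mathbb Z/3$.

Consider the subtree spanned by the components of $Q$. Add the blocks at its branch points to $Q$ as new components, and insert $M_{11}$ between adjacent components. There are still finitely many possibilities for $Q$. Each component $\Gamma$ of the rest of the tree now meets $Q$ in at most two necks.

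Fill the boundary of $Q$ with copies of $S^1\times B^3$, and let $F$ be the connected sum of the resulting components. Assign a generator to each neck. For a neck of $Q$, it is an element of $\pi_1F$. Up to inverting generators, the elementary blocks impose the relations
$$N_1:\ x=1,\qquad N_3:\ xyz=1,\qquad M_{11}:\ x=y,\qquad M_{111}:\ x=y=z,\qquad M_{12}:\ y=x^2,$$
and $M_1$ imposes none.

Each of these blocks is a connected sum of copies of $S^1\times B^3$, one per neck, surgered along its relators. So $M'$ is obtained from $F\#_k(S^1\times S^3)$ by surgery along the relators, with one summand for each neck not on $Q$. A relation $y=w$, where $w$ does not involve $y$, cancels the summand of $y$.

*Eliminating generators.* Call the necks of $Q$ *known*. Whenever a relation expresses a further generator as a word in known ones, cancel it and call it known. We claim that all necks become known.

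Otherwise, grow a set $S$ of unknown necks outwards from a single one. At $M_{11}$ or $M_{111}$, add all the necks. At $N_3$, add one other unknown neck. At $M_1$, or at the neck $x$ of $M_{12}$, stop. On reaching the neck $y$ of $M_{12}$, discard $S$ and restart from its neck $x$, which is unknown.

Each restart takes place in a smaller subtree, so the process ends. The indicator function of the final $S$ satisfies all the relations modulo 2 and vanishes on the necks of $Q$. It defines a surjection $\pi_1M'\to\mathbb Z/2$, a contradiction. So $M'$ is obtained from $F$ by surgery on the unused relators.

*Bounding the relators.* Let $\alpha,\beta$ be the elements of $\pi_1F$ at the necks where $\Gamma$ meets $Q$, with $\beta=1$ if there is only one. Direct each neck away from the block that made it known. Since $\Gamma$ is a tree, at most one incoming neck of a block depends on $\alpha$, and at most one depends on $\beta$. Moreover, $\alpha$ and $\beta$ enter through different necks at no more than one block.

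Consequently there is a single element $\omega=\alpha^{\pm2^i}\beta^{\pm2^j}$ such that every unused relator of $\Gamma$ is conjugate to $w^{\pm2^l}$ for some $w\in\{1,\alpha,\beta,\omega\}$. For each $w$, the relator with least $l$ implies the others. So at most three relators for each $\Gamma$ imply all the rest.

Surgery on these gives a manifold $M''$. The remaining circles are null-homotopic in $M''$, so each contributes a summand $S^2\times S^2$ or $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. This proves the first statement.

*The two consequences.* The number $b_2(M'')$ is bounded in terms of $n$. So $b_2$ is bounded for irreducible $M$, and (1) follows from Freedman's classification [F].

In (2), fact (SW1) shows that $M$ is a blow-up of $M''$. The surgery circles generate $H_1(F;\mathbb Z)$. If they were rationally dependent, some belt sphere would be rationally nonzero, contradicting (SW2). So they form a basis. By (SW3), the intersection form and Seiberg–Witten function of $M''$ depend only on $F$, up to sign. ∎

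*Proof of Theorem C.* Apply Proposition 2.2 to the network of a shadow realizing $c^*(M)$. Every $L_e$ separates. If $L_e=S^1\times S^2$, its sphere is rationally trivial by (SW2). By Mayer–Vietoris, the spaces $H_2(W_A;\mathbb Q)$ therefore span $H_2(M;\mathbb Q)$, and $b^+(M)=\sum b^+(W_A)$.

No $L_e$ has $b^+>0$ on both sides. When $\pi_1L_e$ is finite, this is (SW1). When $L_e=S^1\times S^2$, the manifold $M$ is obtained by surgery on one circle in the connected sum of the two closed-up sides. This circle is rationally nonzero, because its belt sphere is rationally trivial. So (SW3) and (SW1) apply.

Hence $b^+(M)=b^+(W_A)$ for a single piece $A$. By Proposition 2.2(3), this is at most the dimension of the space of linear relations among the cores of the ports in $H_1(A;\mathbb Q)$. For a piece without vertices, that dimension is at most 2.

For a vertex piece, a relation is a weighting of the sheets that sums to zero along each triple line. Near one vertex, such weightings form a 3-dimensional space. Those vanishing along a given adjacent triple line form a 1-dimensional space. Following a spanning tree through the $k$ vertices, the dimension is at most $3+(k-1)\le c^*(M)+2$. ∎

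## 8. Proof of Theorem D

Remove invariant balls around the sixteen fixed points of $-1$ on $T^4$, and take the quotient. Glue fourteen of its boundary components in pairs. This gives a manifold $W$ bounded by two copies of $\mathbb{RP}^3$. Let $R_k$ be the cyclic union of $k$ copies of $W$, glued along $L_1,\dots,L_k\cong\mathbb{RP}^3$.

**The numbers $c^*(R_k)$ are bounded.** Write $\mathbb{RP}^3=U\cup U'$ as a union of solid tori, compatibly with the gluing. Take a handle decomposition of $W$ relative to $\partial W$ without 0-handles. Arrange that the cores of its 1-handles end on the cores of the two copies of $U'$.

Removing neighbourhoods of these arcs leaves a 2-handlebody $W'$. It has a shadow whose boundary consists of the cores of the two copies of $U$ [T, CT]. The union of $k$ copies of this shadow has, as regular neighbourhood, $k$ copies of $W'$ glued along the solid tori $U$. The complement is a neighbourhood of a connected graph. So the union is a shadow of $R_k$, and its singular components have size independent of $k$.

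**The groups $\pi_1L_j$ are pairwise non-conjugate.** The sixteen boundary components above carry pairwise non-conjugate, self-centralizing involutions of $\mathbb Z^4\rtimes\mathbb Z/2$. Consider the Bass–Serre tree of the splitting along all copies of $\mathbb{RP}^3$. Distinct edges at a vertex have distinct stabilizers, so an involution fixes at most one edge. The assertion follows.

**A cup product.** Let $x\in H^1(R_k;\mathbb Z/2)$ be the class dual to any one of the $L_j$. The double covers coming from $T^4$ glue to give a class $a\in H^1(R_k;\mathbb Z/2)$ that is nonzero on each $L_j$. Then
$$\langle xa^3,[R_k]\rangle=\langle a^3,[\mathbb{RP}^3]\rangle=1.$$

We claim that for a fixed closed 4-manifold $V$ and all large $k$, every homomorphism $\rho:\pi_1V\to\pi_1R_k$ satisfies $\rho^*x\smile\rho^*a=0$.

Triangulate $V$. Pull back the splitting along $L_1,\dots,L_k$ to a system of disjoint tracks in the 2-skeleton, as in [D]. Each track has a label $j$, and its fundamental group maps into a conjugate of $\pi_1L_j$. By the Kneser–Dunwoody bound [D, §2], the number of parallelism classes of tracks is bounded in terms of $V$ alone. Parallel tracks with nontrivial image have the same label, by non-conjugacy.

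So for large $k$ there is a label $j$ all of whose tracks have trivial image. The class $\rho^*x$ is supported near these tracks, where $\rho^*a$ vanishes. The product is therefore zero on the 2-skeleton, and hence on $V$. This proves the claim.

**Conclusion.** Suppose all the $R_k$ were glued from a finite set of blocks, which we may take to be connected. Filling the boundaries with copies of $S^1\times B^3$ gives finitely many closed manifolds and does not change fundamental groups. Attaching $S^1\times B^3\times I$ along each neck gives a cobordism from $R_k$ to a disjoint union of these closed manifolds. The classes $x$ and $a$ extend over it.

By the claim, $\langle xa^3,[R_k]\rangle=0$ for large $k$. This is a contradiction. Allowing connected sums with $\pm\mathbb{CP}^2$ does not affect the argument. ∎
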